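\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}\newcommand{\BB}{\mathbb B}\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\bX}{\mathbf X}
\newcommand{\Ainf}{A_{\mathrm{inf}}}\newcommand{\BdR}{B^+_{\mathrm{dR}}}
\newcommand{\crys}{\mathrm{crys}}\newcommand{\FF}{\mathrm{FF}}
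\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Spa}{\mathrm{Spa}}\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Spf}{\mathrm{Spf}\,}
\newcommand{\End}{\mathrm{End}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\lra}{\longrightarrow}\newcommand{\ti}{\widetilde}
\newcommand{\wh}{\widehat}\newcommand{\ol}{\overline}
\newcommand{\step}[1]{\par\underline{Step #1}:}

\begin{document}
\title{Stable admissibility of $F$-isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth affine variety over a perfect field of characteristic $p>0$ and let $\cX$ be a smooth formal lift of $X$. We prove that every convergent $F$-isocrystal on $X$, after a constant one is added, is associated with a crystalline $\Z_p$-local system on the generic fiber of $\cX$ over a finite extension of the base field. If the $F$-isocrystal is overconvergent, the local system can be chosen to extend to a strict neighborhood. We also prove a version for projective $\cX$, with $\Q_p$-local systems whose Hodge--Tate weights lie in the optimal range.
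\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X$ be a smooth connected variety over a perfect field $k$ of characteristic $p>0$, and put $W=W(k)$, $K=W[1/p]$. By a theorem of Crew \cite{crew}, unit-root convergent $F$-isocrystals on $X$ are the same as $p$-adic representations of $\pi_1(X)$. Tsuzuki \cite{tsuzuki} for curves, and Kedlaya \cite{swan} in general, showed that the overconvergent ones correspond to representations with finite local monodromy. Shiho \cite{shiho} deduced from his purity theorem that this condition can be tested on finitely many valuations.

These results concern slope zero only. To see other slopes in a representation, one passes to characteristic $0$. If $\cX$ is a smooth formal lift of $X$, a crystalline local system on the generic fiber of $\cX$ has an associated $F$-isocrystal on $X$ \cite{faltings,gr,gy}, whose slopes can be arbitrary. Which $F$-isocrystals arise in this way?

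When $X$ is a point, all of them do, by Colmez--Fontaine \cite{cf} and Fontaine--Rapoport \cite{fr}. In positive dimension one has to find a Hodge filtration with two properties. It must satisfy Griffiths transversality, which is an overdetermined system of differential equations. It must also be admissible at every point of the generic fiber, including the non-classical ones. The constructions known to us start from objects of a special kind: $p$-divisible groups, liftable smooth proper families, Fontaine--Laffaille modules \cite{faltings}, periodic Higgs bundles \cite{lsz} or rigid connections \cite{eg}.

We show that, up to a constant summand, there is no obstruction at all. Suppose that $X$ is affine and let $E$ be any convergent $F$-isocrystal on $X$. Our main result (Theorem \ref{main}) gives a constant $F$-isocrystal $D$, a finite extension $K'$ of $K$ and a crystalline $\Z_p$-local system $\LL$ on $\cX_{K'}$ such that
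$$D_{\crys}(\LL)\cong E\oplus D.$$
If $E$ is overconvergent, $\LL$ can be chosen to extend to a strict neighborhood of $\cX_{K'}$. There is no assumption on $p$, on the dimension, on the Newton polygons or on the ramification at infinity. Since $D$ is constant, the isocrystals $E\oplus D$ and $E$ have the same monodromy group. As a consequence, every irreducible $\ell$-adic local system with finite determinant on a smooth affine variety over a finite field has its crystalline companion inside the $F$-isocrystal of a $p$-adic local system in characteristic $0$ (Corollary \ref{ladic}).

Our second result (Theorem \ref{proj}) allows $\cX$ to be projective. If the slopes of $E$ lie in $[0,w]$, it gives the same isomorphism for a $\Q_p$-local system $\LL$ with Hodge--Tate weights in $[0,w]$. Here $\LL$ is a representation of de Jong's fundamental group \cite{dejong} and need not have a lattice. On an elliptic curve, one can in general neither require a lattice nor omit $D$ (Example \ref{ex}). We do not know whether $D$ can be omitted for affine $X$.

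We use the description of $p$-adic local systems by vector bundles on Fargues--Fontaine curves \cite{ff,kl,sw}. The passage from $F$-isocrystals to such bundles is known in other forms; see \cite[\S 6]{fargues} and \cite{gr}, and \cite{ablrs} for overconvergent questions. The new part is the construction of the filtration. We first deform the Frobenius of $E\oplus D$ to a Breuil--Kisin--Fargues module, which gives a $\BdR$-lattice by Dwork's trick (compare \cite{gl}). Colmez's theorem on the density of $\ol K$ in $\BdR$ \cite{colmez} turns this lattice into a filtration. Pulling back by a high power of Frobenius makes the filtration almost horizontal, and a small perturbation then makes it transversal. This last step is modeled on the use of free maps by Nash and Gromov \cite{gromov}.

Section 1 fixes notation and recalls the results we quote. Section 2 constructs local systems from admissible filtrations, keeping track of lattices and of overconvergence. Section 3 produces admissible filtrations which are not yet transversal, and Section 4 proves the main theorem. Section 5 treats the projective case by a different, Bertini-type argument. Section 6 contains applications and the example.

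\section{Preliminaries}

Let $\sigma$ be the Frobenius of $K$. Fix an algebraic closure $\ol K$ with completion $C$, and normalize $|p|=p^{-1}$. The letters $K',K''$ denote finite extensions of $K$ in $\ol K$. All $F$-isocrystals are taken over $K$, for the $p$-th power Frobenius. One is called constant if it is pulled back from $\Spec k$. We write $K(-j)$ for the constant one of rank one with Frobenius $p^j\sigma$.

A filtration of a vector bundle with integrable connection $\nabla$ is a finite decreasing filtration by subbundles. It is \emph{transversal} if $\nabla\Fil^i\subseteq\Fil^{i-1}\otimes\Omega^1$ for all $i$.

Let $\cX$ be a smooth formal scheme over $W$ with special fiber $X$. Let $E$ be a convergent $F$-isocrystal on $X$, with a transversal filtration $\Fil$ of its realization on $\cX_{K'}$. Evaluating $E$ on the thickenings $A_{\crys}(A^+)\to A^+/p$ and inverting Fontaine's element $t$ gives a sheaf $\BB_{\crys}(E)$ on the pro-\'etale site of $\cX_{K'}$. Following \cite{faltings,gr}, a $\Z_p$- or $\Q_p$-local system $\LL$ is \emph{associated with} $(E,\Fil)$ if there is a Frobenius-equivariant isomorphism
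$$\LL\otimes\BB_{\crys}\cong\BB_{\crys}(E)$$
which is filtered after extension of scalars to $\BB_{\mathrm{dR}}$. Then $\LL$ is crystalline, and $D_{\crys}(\LL)$ is the base change of $E$ to the residue field of $K'$. The jumps of $\Fil$ are the Hodge--Tate weights of $\LL$. We say that $\LL$ is associated with $E$ if this holds for some $\Fil$.

A \emph{test space} is an affinoid perfectoid space $T=\Spa(A,A^+)$ over $K$ such that $A$ contains compatible $p$-power roots of $p$ and compatible primitive $p$-power roots of unity. Choose $\varpi\in A^{\flat+}$ with $\varpi^\sharp=p$, so that $A^{\flat+}/\varpi=A^+/p$. Put $\Ainf(T)=W(A^{\flat+})$. The element $\xi=p-[\varpi]$ generates the kernel of $\theta:\Ainf(T)\to A^+$, and $\BdR(T)$ is the $\xi$-adic completion of $\Ainf(T)[1/p]$. The ring $\BdR(T)/\xi^m$ is a Banach algebra, and the images of the $p^\nu\Ainf(T)$ form a basis of neighborhoods of $0$ in it. By \cite[Th\'eor\`eme 3.1]{colmez},
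\begin{equation}\label{dense}
\ol K\text{ is dense in }\BdR(C)/\xi^m\text{ for every }m.
\end{equation}

For $0<a\le b<\infty$, let $Y_{[a,b]}=Y_{T,[a,b]}$ be the locus $|p|^b\le|[\varpi]|\le|p|^a\ne0$ in $\Spa\,\Ainf(T)$, and let $B_{[a,b]}$ be its ring of functions. We also use
$$B_{[a,\infty]}=\cO\bigl(|[\varpi]|\le|p|^a\neq0\bigr),\qquad B_{[0,b]}=\cO\bigl(|p|^b\le|[\varpi]|\ne0\bigr)\subseteq W(A^\flat).$$
For $b=1$ and $b=p$ there is an exact sequence \cite[proof of Proposition II.2.5]{fs}
\begin{equation}\label{split}
0\lra\Ainf(T)[1/p]\lra B_{[1,\infty]}\oplus B_{[0,b]}[1/p]\lra B_{[1,b]}\lra0.
\end{equation}

Put $I=[3/4,3p/4]$. The Fargues--Fontaine curve $\FF_T$ is obtained from $Y_I$ by identifying its two ends through the Frobenius $\varphi$. The divisor $\infty=\{\xi=0\}$ lies in the interior of $Y_I$. The completion of a vector bundle $\cV$ along $\infty$ is a finite projective $\BdR(T)$-module $\wh\cV$. For a finite projective lattice $\Lambda\subset\wh\cV[1/\xi]$, we write $\cV[\Lambda]$ for the Beauville--Laszlo modification of $\cV$ with completion $\Lambda$.

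We call $\cV$ \emph{admissible} if it is trivial at every geometric point of $T$. We call it \emph{\'etale} if $\cV\cong\LL\otimes\cO$ for a $\Z_p$-local system $\LL$ on $T$. The following facts are in \cite[\S\S 7, 8]{kl} and \cite[Lecture 22]{sw}; for (1) and (2) see also \cite[II.2.19, II.2.20]{fs}, and for (4) see also \cite{diamonds}.

\begin{theorem}\label{kl}
Let $T=\Spa(A,A^+)$ be a test space.
\begin{enumerate}
\item[(1)] The functor $\LL\mapsto\LL\otimes\cO$ is an equivalence from $\Q_p$-local systems on $T$ to admissible bundles on $\FF_T$.
\item[(2)] The set of points of $T$ at which a given bundle is geometrically trivial is open. A point belongs to it if and only if its rank one generization does.
\item[(3)] Let $M_0$ be a finite projective $\Ainf(T)$-module with an isomorphism $(\varphi^*M_0)[1/\xi]\cong M_0[1/\xi]$. The bundle obtained by gluing the ends of $M_0\otimes B_I$ is \'etale.
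\item[(4)] The categories of $\Z_p$- and $\Q_p$-local systems do not depend on $A^+$, and satisfy descent for the $v$-topology. The $\Z_p$-lattices in a $\Q_p$-local system form an \'etale sheaf. In particular, the set of lattices over a cofiltered limit of test spaces is the colimit of the sets of lattices.
\end{enumerate}
\end{theorem}

We need openness in the following uniform form.

\begin{lemma}\label{perturb}
Suppose that $\cV[\Lambda]$ is admissible $($resp.\ \'etale$)$ on $\FF_T$, and let $w_1,\dots,w_r\in\End(\wh\cV)$. There is an integer $\nu$ with the following property. For every morphism $h:T'\to T$ of test spaces and all $c_i\in p^\nu\Ainf(T')$, the endomorphism $u=1+\sum c_i\,h^*w_i$ is invertible, and $(h^*\cV)[u(h^*\Lambda)]$ is admissible $($resp.\ \'etale$)$.
\end{lemma}

Here and below a morphism of test spaces need not be $K$-linear.

\begin{proof}
Let $T_\nu\to T$ be the test space whose tilt is the perfectoid unit polydisc with coordinates $z_{ij}$ ($1\le i\le r$, $j\ge\nu$). It carries the universal tuple $c_i=\sum_{j\ge\nu}[z_{ij}]p^j$. The $T_\nu$ form a decreasing sequence of closed subspaces with limit $T$.

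For large $\nu$, the universal $u-1$ is topologically nilpotent modulo $\xi$, so $u$ is invertible. The resulting bundle on $\FF_{T_\nu}$ restricts to $\cV[\Lambda]$ over $T$. By Theorem \ref{kl}(2) and quasi-compactness, it is admissible after we enlarge $\nu$. By Theorem \ref{kl}(4), a lattice over $T$ extends to some $T_\nu$.
\end{proof}

\section{Filtered $F$-isocrystals and local systems}

In Sections 2--4 we fix a smooth affine scheme
$$\bX=\Spec W[x_1,\dots,x_N]/(f_1,\dots,f_q)$$
with special fiber $X=\Spec R_0$ and $p$-adic completion $\cX=\Spf R$. By Elkik's theorem every smooth affine $X$ occurs in this way. We also fix a Frobenius lift $\sigma_R$ on $R$.

We extend $\sigma$ to affine space by $\sigma^*x_i=x_i^p$. For $\rho=p^r$ with $r\in\Z[1/p]$, $r\geq 0$, put
$$U_\rho=\{|x_i|\le\rho,\ |f_j|\le\rho|p|\}\subset\mathbb A_K^{N,\mathrm{an}},\qquad V=U_1.$$
Then $\cX_K\subseteq V$ and $\sigma(V)\subseteq V$. The sets $U_\rho\cap\bX_K^{\mathrm{an}}$ with $\rho>1$ are cofinal among the strict neighborhoods of $\cX_K$ in $\bX_K^{\mathrm{an}}$.

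Let $E$ be a convergent or an overconvergent $F$-isocrystal on $X$. By \cite[\S 2]{berthelot}, it gives a bundle with integrable connection, again written $E$, on
$$V'=\{|x_i|\le\rho_0,\ |f_j|\le p^{-1/2}\}.$$
Here $\rho_0=1$ in the convergent case, and $\rho_0>1$ is close to $1$ in the overconvergent case. The Taylor isomorphism of $E$ converges on $\{(x,x')\in V'\times V':|x_i-x_i'|\le p^{-1/2}\}$. The Frobenius structure is a horizontal isomorphism $\Phi:\sigma^*E\to E$ on $V'\cap\sigma^{-1}V'$. Below, $\rho=1$ in the convergent case, and $\rho\ge1$ is sufficiently close to $1$ in the overconvergent case.

Let $x:T\to U_\rho$ be a test space. A \emph{lift} of $x$ is a tuple $\ti x\in([\varpi]^{-r}\Ainf(T))^N$ with $\theta(\ti x)=x$. For two lifts $\ti x,\ti x'$, the elements
$$f_j(\ti x),\qquad(\sigma^*f_j)(\ti x),\qquad\ti x_i-\ti x_i',\qquad\varphi(\ti x_i)-\ti x_i^{\,p}$$
lie in $(p,[\varpi])[\varpi]^{-cr}\Ainf(T)$, where $c$ depends only on $p$ and the degrees of the $f_j$. On $Y_I$ they have absolute value at most $p^{-3/4+cpr}$, which is less than $p^{-1/2}$ for small $r$.

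Hence $\ti x$ and $\sigma\circ\ti x$ map $Y_I$ to $V'$. On the end $Y_{[3/4,3/4]}$, the Taylor isomorphism and $\Phi$ give
$$\varphi^*\ti x^*E\cong\ti x^*\sigma^*E\cong\ti x^*E.$$
This glues $\ti x^*E$ to a bundle $\cE_T$ on $\FF_T$. By the cocycle condition, $\cE_T$ is independent of $\ti x$ up to canonical isomorphism, and it is functorial in $T$. For $T$ over $\cX_K$ it is also independent of the embedding of $\bX$, as one sees by passing to the product of two embeddings.

\begin{lemma}\label{model}
Let $T$ be a test space over $V$. There is a homomorphism $\ti y:R\to\Ainf(T)$ with $\varphi\ti y=\ti y\sigma_R$ which lifts the natural map $R_0\to A^+/p$. The bundle $\cE_T$ is the one attached to the $\varphi$-module $M=\Gamma(\cX_K,E)\otimes_{R,\ti y}\Ainf(T)$.

If $T$ is a geometric point of rank one, the slopes of $\cE_T$ are the negatives of the Newton slopes of $E$ at the specialization of $T$.
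\end{lemma}

\begin{proof}
By smoothness, $R_0\to A^+/p=A^{\flat+}/\varpi$ lifts to a map $y:R_0\to A^{\flat+}$ of $k$-algebras. Let $\ti y$ be the composite of $W(y)$ with the map $R\to W(R_0)$ defined by $\sigma_R$. Then $\ti y\equiv\ti x$ modulo $(p,[\varpi])$. So the Taylor isomorphism identifies $\ti y^*E$ with $\ti x^*E$, compatibly with Frobenius.

For a geometric point, choose a $k$-algebra section of the map from $A^{\flat+}$ to its residue field. Then $y$ is congruent to a constant point modulo some pseudo-uniformizer. For large $a$, the Taylor isomorphism identifies the two pull-backs of $E$ on $Y_{[a,pa]}$. This gives the last assertion.
\end{proof}

Now let $Z$ be either $\cX_K$ or $U_\rho$, and let $\Fil$ be a transversal filtration of $E$ on $Z_{K'}$. Let $T$ be a test space over $Z_{K'}$. If $Z=\cX_K$, we use only lifts $\ti x\in\cX(\Ainf(T))$. A lift extends uniquely to a continuous homomorphism $\cO(Z_{K'})\to\BdR(T)$ lifting the given map to $A$. Put
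$$\Lambda_T=\sum_i\xi^{-i}\,\ti x^*\Fil^i\ \subset\ \wh\cE_T[1/\xi].$$
Two lifts are congruent modulo $\xi$, and the Taylor isomorphism between them is $e\mapsto\sum_\alpha(\ti x'-\ti x)^\alpha\nabla^\alpha e/\alpha!$. By transversality, $\Lambda_T$ does not depend on $\ti x$.

Let $S_\rho$ be the test space obtained from $U_{\rho,C}$ by adjoining all $p$-power roots of the $x_i$, and put $S=S_1$.

\begin{proposition}\label{descent}
Let $\Fil$ be a transversal filtration of $E$ on $Z_{K'}$, with $Z=\cX_K$ or $Z=V$.
\begin{enumerate}
\item[(1)] Suppose that $\cE_T[\Lambda_T]$ is admissible for some test space $T$ surjecting onto $Z_{K'}$. Then these bundles come from a $\Q_p$-local system $\LL$ on $Z_{K'}$, whose restriction to $\cX_{K'}$ is associated with $(E,\Fil)$.
\item[(2)] If $Z=V$ and $\cE_S[\Lambda_S]$ is \'etale, then $\LL$ has a $\Z_p$-lattice.
\item[(3)] Suppose in \textup{(2)} that $E$ is overconvergent and that $\Fil$ extends to a transversal filtration on some $U_{\rho,K'}$ with $\rho>1$. Then, after decreasing $\rho>1$, the local system $\LL$ and one of its lattices extend to $U_{\rho,K'}$.
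\end{enumerate}
\end{proposition}

\begin{proof}
\underline{Step 1}: Admissibility is a pointwise condition, so it holds for all test spaces over $Z_{K'}$. Theorem \ref{kl}(1) and $v$-descent give $\LL$.

\step2 We prove that $\LL$ is associated with $(E,\Fil)$. Let $T$ be a test space in the pro-\'etale site of $\cX_{K'}$ on which $\LL$ is constant, and let $M$ be as in Lemma \ref{model}. For large $m$, a section of $\LL$ gives a section of $\cE_T(m\infty)$. Multiplying by $t^m$, we obtain $v\in M\otimes B_{[1,p]}$ with $\psi v=v$ in $M\otimes B_{[1,1]}$, where $\psi=p^{-m}\varphi_M$.

Use \eqref{split} to write $v=v^++v^-$, with $v^+$ over $B_{[1,\infty]}$ and $v^-$ over $B_{[0,p]}[1/p]$. Then $(1-\psi)v^-=-(1-\psi)v^+$ belongs to $M$, again by \eqref{split}. For large $m$ the operator $\psi^{-1}$ is $p$-adically contracting on $M$ and on $M\otimes W(A^\flat)$, so $1-\psi$ is bijective on both. Therefore $v^-\in M$, and $v\in M\otimes B_{[1,\infty]}$.

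The Frobenius of $B_{\crys}^+$ factors through $B_{\max}^+=B_{[1,\infty]}$. Hence $v=\psi v$ defines, functorially in $T$, an element of $M\otimes B_{\crys}^+$. This gives a Frobenius-equivariant map $\LL\otimes\BB_{\crys}\to\BB_{\crys}(E)$, and the same argument for the duals gives its inverse. It carries $\LL\otimes\BdR(T)$ onto $\Lambda_T$, which is the compatibility with the filtrations. This proves (1).

\step3 In the situation of (3), the limit of the $S_\rho$ for $\rho>1$ is a test space with the same ring of functions as $S$ and a possibly smaller ring $A^+$. So our bundle is \'etale over this limit. By Theorem \ref{kl}(2), (4), it is \'etale over some $S_\rho$ with $\rho>1$. As in Step 1, $\LL$ extends to $U_{\rho,K'}$.

\step4 For (2) and (3), it remains to descend a lattice from $S_\rho$ to $U_{\rho,K'}$, where $\rho\geq1$. The profinite group $\Gamma=\Z_p(1)^N\rtimes\mathrm{Gal}(\ol K/K')$ acts continuously on $S_\rho$, transitively on the geometric fibers over $U_{\rho,K'}$. The two pull-backs of a lattice to $S_\rho\times\Gamma$ agree on $S_\rho\times\{1\}$. By Theorem \ref{kl}(4), its stabilizer is therefore open. The sum of its finitely many translates is an invariant lattice, and it descends.
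\end{proof}

\section{\'Etale modifications}

To treat both cases at once, put $\cA=\cO(V)$ in the convergent case and $\cA=\varinjlim_{\rho>1}\cO(U_\rho)$ in the overconvergent case. Write $\cA_{K'}=\cA\otimes_KK'$. We regard $E$ as a finite projective $\cA$-module with $\nabla$ and $\Phi$.

Write $S=\Spa(A,A^+)$ and $B=\BdR(S)$. On $S$ we always use the lift $\ti x_i=[x_i^\flat]$, where $x_i^\flat=(x_i,x_i^{1/p},\dots)$. The aim of this section is the following result, in which transversality plays no role.

\begin{proposition}\label{graded}
After taking a Tate twist of $E$ and adding a constant $F$-isocrystal, there are a finite extension $K'$ and a decomposition of $\cA_{K'}$-modules
$$E\otimes_KK'=H_0\oplus\dots\oplus H_m$$
such that $\cE_S\bigl[\bigoplus_j\xi^{-j}\ti x^*H_j\bigr]$ is \'etale.
\end{proposition}

\begin{proof}
For an idempotent endomorphism $e$ and a scalar $z$, put $\delta_e(z)=1-e+ze$.

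\step1 We first arrange that $\Gamma(\cX_K,E)=P[1/p]$ for a finite projective $R$-module $P$, and that its Frobenius with respect to $\sigma_R$ is
\begin{equation}\label{factor}
\delta_{e_1}(p)\cdots\delta_{e_m}(p)\circ\gamma,
\end{equation}
where $m\ge 1$, the $e_i\in\End(P)$ are idempotents, and $\gamma:\sigma_R^*P\to P$ is an isomorphism.

Since $R$ and $R_0$ are regular, we have the localization sequence
$$K_1(R)\to K_1(R[1/p])\xrightarrow{\ \partial\ }K_0(R_0)\to K_0(R)\to K_0(R[1/p])\to0.$$
The map $K_0(R_0)\to K_0(R)$ is zero, because projective $R_0$-modules lift to $R$. Thus $K_0(R)=K_0(R[1/p])$. After adding a trivial $F$-isocrystal, we therefore find $P$ and some isomorphism $\gamma$. The Frobenius is then $a\gamma$ with $a\in\Aut(P[1/p])$.

We claim that, for large $n$, the element $a\oplus1$ lies in the group generated by $\Aut(P\oplus R^n)$ and the $\delta_e(p)$ for idempotents $e\in\End(P\oplus R^n)$. Suppose first that $P$ is free. The classes $\partial\delta_e(p)$ generate $K_0(R_0)$. So, up to the listed generators, $a\oplus1$ is a product of elementary matrices over $R[1/p]$. Each of these is conjugate, by a power of some $\delta_e(p)$, to an elementary matrix over $R$. In general, choose $Q$ with $P\oplus Q=R^u$ and apply the free case to $a\oplus1_Q$. Then extend all factors by the identity on the last summand of $(P\oplus Q\oplus R^v)\oplus P\cong P\oplus R^{u+v}$. This proves the claim.

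Finally, $\delta_e(p)^{-1}=p^{-1}\delta_{1-e}(p)$ and $g\delta_e(p)g^{-1}=\delta_{geg^{-1}}(p)$. So we reach \eqref{factor} after a Tate twist.

\step2 We enlarge $P$ and deform \eqref{factor}. Put $P_0=P$. Choose inductively free $R$-modules $F_i$ and split injections $\iota_i:P_{i-1}\to F_i$, and put $P_i=P_{i-1}\oplus F_i$ for $1\le i\le m$.

Regard $\iota_i$ as an endomorphism of $P_m$ which vanishes on $F_i,\dots,F_m$. Extend $e_i$ to $P_m$ by $1$ on $F_i$ and by $0$ on the other $F_j$. Extend $\gamma$ by means of bases of the $F_j$. Then \eqref{factor}, now on $P_m$, is the Frobenius of the direct sum of $E$ and copies of $K(-1)$. We replace $E$ by this sum.

Take $\ti y$ as in Lemma \ref{model}. On $M_0=P_m\otimes_{R,\ti y}\Ainf(S)$ define
$$g_0=1,\qquad g_i=g_{i-1}\,(1+[\varpi]\iota_i)\,\delta_{e_i}(\xi).$$
The map $g_i$ preserves $L_i=P_i\otimes_RB$ and is the identity on $F_j$ for $j>i$. We claim that there is a decomposition
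\begin{equation}\label{type}
L_i=\bigoplus_{j=0}^iL_{ij}\qquad\text{with}\qquad g_iL_i=\bigoplus_{j=0}^i\xi^jL_{ij}.
\end{equation}
This is clear for $i=0$. For $i>0$, the module $J=(1-e_i)L_i$ is a direct summand of $L_{i-1}$. Write $F_i\otimes B=\iota_iJ\oplus J''$ and put
$$J'=\{g_{i-1}v+[\varpi]\iota_iv:v\in J\}.$$
The element $[\varpi]$ is a unit in $B$. Hence
$$L_i=L_{i-1}\oplus J'\oplus J'',\qquad g_{i-1}L_i=g_{i-1}L_{i-1}\oplus J'\oplus J''.$$
Since $\delta_{e_i}(\xi)L_i=J+\xi L_i$, we get
$$g_iL_i=J'+\xi g_{i-1}L_i=\xi g_{i-1}L_{i-1}\oplus J'\oplus\xi J''.$$
This proves \eqref{type} by induction.

\step3 Let $\Psi$ and $\ti\Psi$ be the $\varphi$-semilinear endomorphisms of $M_0$ given by \eqref{factor} and by $g_m\gamma$, respectively. They are congruent modulo $[\varpi]$. The first defines $\cE_S$. The second defines a bundle $\cF$, which is \'etale by Theorem \ref{kl}(3).

We compare them by Dwork's trick. We have $\Psi^{-1}M_0\subseteq p^{-m}M_0$. So the linear maps $\kappa_n=\ti\Psi^n\Psi^{-n}$ satisfy
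$$\kappa_{n+1}-\kappa_n=\ti\Psi^n(\ti\Psi-\Psi)\Psi^{-n-1}\ \in\ [\varpi]^{p^n}p^{-m(n+1)}\End(M_0).$$
They converge over every $B_{[a,\infty]}$ with $a>0$ to a map $\kappa$ with $\kappa\Psi=\ti\Psi\kappa$. The estimate shows that $\kappa$ is invertible when $a>m$. As $g_m$ is invertible away from $\xi=0$, the functional equation shows that $\kappa$ is invertible when $a>1$. Thus $\varphi^*\kappa$ is invertible on $Y_I$.

Using the functional equation once more, we see that $\kappa:\cE_S\to\cF$ is an isomorphism away from $\infty$, and that it maps $\wh\cE_S$ onto $g_mL_m\subseteq L_m=\wh\cF$. By \eqref{type} we obtain a decomposition
$$\wh\cE_S=Q_0\oplus\dots\oplus Q_m\quad\text{such that}\quad\cE_S\Bigl[\bigoplus_j\xi^{-j}Q_j\Bigr]\cong\cF\text{ is \'etale}.$$

\step4 We approximate this decomposition. Put
$$\ti\cA=\bigcup_n\cA[x_1^{1/p^n},\dots,x_N^{1/p^n}]\otimes_K\ol K.$$
The lift $\ti x$ extends to $\ti\cA\to B$ by $x_i^{1/p^n}\mapsto[(x_i^\flat)^{1/p^n}]$. The image of $\ti\cA$ is dense in $A$. Its closure in $B/\xi^m$ is a subring which contains $\xi$, by \eqref{dense}. Since $\theta$ is open, induction on $m$ shows that the image is dense in $B/\xi^m$.

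Every finite projective $A$-module comes from $\ti\cA$. Indeed, approximate an idempotent matrix over $A$ by a matrix $a$ over $\ti\cA$. Then $a^2-a$ is small on a finite cover of $V$, and in the overconvergent case also on that of some $U_\rho$ with $\rho>1$. Newton's iteration gives an idempotent over $\ti\cA$ close to the original one, hence conjugate to it. Moreover, a map of finite projective $\ti\cA$-modules is an isomorphism if it becomes one over $A$, because $S$ surjects onto these finite covers of $V$.

As $B$ is $\xi$-adically complete, there are therefore finite projective $\ti\cA$-modules $G_j$ with $G_j\otimes B\cong Q_j$. Put $G=\bigoplus G_j$, and let $\beta:G\otimes B\to\wh\cE_S$ be the resulting isomorphism. Write $\beta=\sum a_i\beta_i$, where $a_i\in B$ and the $\beta_i$ generate $\Hom(G,E\otimes\ti\cA)$.

Apply Lemma \ref{perturb} to $w_i=\beta_i\beta^{-1}$ to get $\nu$. Choose $a_i'\in\ti\cA$ with $a_i'-a_i\in p^\nu\Ainf(S)+\xi^mB$. Then $\beta'=\sum a_i'\beta_i$ is an isomorphism. The lattice $\beta'(\bigoplus\xi^{-j}G_j\otimes B)$ depends only on $\beta'$ modulo $\xi^m$, so it gives an \'etale bundle by the lemma. Thus $E\otimes\ti\cA=\bigoplus\beta'(G_j)$ is a decomposition of the required kind over $\ti\cA$.

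\step5 It remains to remove the roots of the $x_i$. Extend $\sigma$ to an automorphism of $\ol K$, and so of $C$. Together with $x_i^{1/p^n}\mapsto x_i^{1/p^{n-1}}$, this defines a morphism $\tau:S\to S$ covering $\sigma:V\to V$. We have
$$\ti x\circ\tau=\sigma\circ\ti x=\ti x\circ\varphi,$$
and $\tau$ commutes with $\varphi$. Hence $\Phi$ induces an isomorphism
\begin{equation}\label{tau}
\tau^*\cE_S\cong\cE_S.
\end{equation}
The decomposition of Step 4 is defined over $\cA[x^{1/p^n}]\otimes K''$ for some $n$ and $K''$. Its pull-back by $\tau^n$ is a decomposition of $(\sigma^{n*}E)\otimes K'\cong E\otimes K'$ over $\cA_{K'}$, where $K'=\sigma^n(K'')$. The pull-back of an \'etale bundle is \'etale, so \eqref{tau} finishes the proof.
\end{proof}

\section{The affine case}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $\bX$ be a smooth affine scheme over $W$, with special fiber $X$ and $p$-adic completion $\cX$.
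\begin{enumerate}
\item[(1)] For every convergent $F$-isocrystal $E$ on $X$, there are a constant $F$-isocrystal $D$, a finite extension $K'$ of $K$, and a $\Z_p$-local system $\LL$ on $\cX_{K'}$ associated with $E\oplus D$.
\item[(2)] If $E$ is overconvergent, they can be chosen so that $\LL$ extends to a $\Z_p$-local system on a strict neighborhood of $\cX_{K'}$ in $\bX_{K'}^{\mathrm{an}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may twist $E$ and add constant $F$-isocrystals to it. So we start from the decomposition $H=E\otimes K'=\bigoplus_{i=0}^mH_i$ of Proposition \ref{graded}, and put $\Lambda=\bigoplus\xi^{-i}\ti x^*H_i$. By Proposition \ref{descent}, it is enough to find a transversal filtration over some $\cA_{K''}$ whose modification on $\FF_S$ is \'etale.

\step1 We arrange that there are finite projective $\cA_{K'}$-modules $G_0,\dots,G_m$ with
\begin{equation}\label{free}
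H_i=\bigoplus_{j=i}^m\ \bigoplus_{\alpha\in\N^N,\ |\alpha|=j-i}G_je_\alpha,
\end{equation}
where $G_je_\alpha$ denotes a copy of $G_j$.

We may add $K(-i)$ to $E$ and place it in $H_i$, since this adds the trivial bundle $\cO(-i)(i\infty)$ to $\cE_S[\Lambda]$. Suppose that $G_j$ has been chosen for $j>i$. Add enough copies of $K(-i)$ for the terms of \eqref{free} with $j>i$ to embed in $H_i$ as a direct summand, and let $G_i$ be a complement. Descending induction on $i$ gives \eqref{free}.

For each $j$, fix finitely many $g_{jl}\in G_j$ and $\lambda_{jl}\in G_j^\vee$ such that $g=\sum_l\lambda_{jl}(g)g_{jl}$ for all $g\in G_j$.

\step2 Let $\nu$ be a positive integer and $n=(m+1)\nu$. Put $K''=\sigma^n(K')$, and let $s^*$ denote pull-back by $\sigma^n$, from $\cA_{K'}$ to $\cA_{K''}$. The Frobenius structure gives a horizontal isomorphism $s^*H\cong E\otimes K''$. Write $\nabla_i$ for the action of $\partial/\partial x_i$. These operators commute, and
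\begin{equation}\label{small}
\nabla_i(s^*h)=p^nx_i^{p^n-1}s^*(\nabla_ih).
\end{equation}
Define linear maps $\iota_j:s^*G_j\to s^*H$ by
$$\iota_j(s^*g)=\sum_{|\beta|\le j}\frac{(p^\nu x)^\beta}{\beta!}\,s^*(ge_\beta),$$
and put $v_{jl}=\iota_j(s^*g_{jl})$. Define a linear endomorphism $u$ of $s^*H$ by
$$u\bigl(s^*(ge_\alpha)\bigr)=p^{-\nu|\alpha|}\sum_ls^*\bigl(\lambda_{jl}(g)\bigr)\,\nabla^\alpha v_{jl}\qquad(g\in G_j,\ |\alpha|\le j).$$

\step3 We show that $u$ is close to $1$. Expand $p^{-\nu|\alpha|}\nabla^\alpha v_{jl}$ by the Leibniz rule. The terms in which all derivatives fall on the monomials add up to
$$\sum_{\beta\ge\alpha,\ |\beta|\le j}\frac{(p^\nu x)^{\beta-\alpha}}{(\beta-\alpha)!}\,s^*(g_{jl}e_\beta).$$
By \eqref{small}, every other term has a factor $p^{n-\nu|\alpha|}$, which is divisible by $p^\nu$. Hence
$$p^{-\nu|\alpha|}\nabla^\alpha v_{jl}-s^*(g_{jl}e_\alpha)\ \in\ \frac{p^\nu}{m!}\sum_{|\beta|,|\gamma|\le j}\Z_p[x]\cdot s^*\bigl(\nabla^\gamma(g_{jl}e_\beta)\bigr).$$
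It follows that there are $w_1,\dots,w_r\in\End(H)$, \emph{independent of $\nu$}, such that
$$u=1+p^\nu\sum_ic_i(x)\,s^*w_i\qquad\text{with }c_i\in\Z_p[x].$$
Applying $\ti x^*$, we get
$$\ti x^*u=1+\sum_ip^\nu c_i([x^\flat])\,\tau^{n*}(\ti x^*w_i),$$
and $c_i([x^\flat])\in\Ainf(S)$. Choose $\nu$ as in Lemma \ref{perturb} for $\cE_S$, $\Lambda$ and the $\ti x^*w_i$, and apply the lemma to $h=\tau^n$. We find that $\ti x^*u$ is invertible, hence so is $u$, and that the modification of $\tau^{n*}\cE_S$ by $(\ti x^*u)(\tau^{n*}\Lambda)$ is \'etale.

This lattice is the one attached to the filtration
$$\Fil^i=u\Bigl(\bigoplus_{i'\ge i}s^*H_{i'}\Bigr)$$
of $s^*H\cong E\otimes K''$. By \eqref{tau}, the corresponding modification of $\cE_S$ is \'etale.

\step4 Finally we check transversality. For $0\le a\le j$, let $J_{j,a}$ be the submodule generated by the $\nabla^\alpha v_{jl}$ with $|\alpha|\le a$, and put $J_{j,-1}=0$. Since $\iota_j$ is linear, $v_{jl}=\sum_{l'}s^*(\lambda_{jl'}(g_{jl}))v_{jl'}$. Differentiating gives
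$$\nabla^\alpha v_{jl}\equiv p^{\nu|\alpha|}u\bigl(s^*(g_{jl}e_\alpha)\bigr)\pmod{J_{j,|\alpha|-1}}.$$
By induction on $a$, we get $J_{j,a}=u(\bigoplus_{|\alpha|\le a}s^*(G_je_\alpha))$. So \eqref{free} gives
$$\Fil^i=\sum_{j\ge i}J_{j,j-i}\qquad(0\le i\le m).$$
Each $\nabla_b$ maps $J_{j,a}$ into $J_{j,a+1}$ for $a<j$, and $\Fil^0$ is the whole module. Thus $\Fil$ is transversal.
\end{proof}

\section{The projective case}

The construction above uses global coordinates and gives no control of the weights. The next theorem removes both defects, at the price of the lattice.

\begin{theorem}\label{proj}
Let $\cX$ be a connected smooth formal scheme over $W$ which is projective or affine. Let $w\ge1$ be an integer, and let $E$ be a convergent $F$-isocrystal on the special fiber whose Newton slopes at all points lie in $[0,w]$. Then there are a constant isoclinic $F$-isocrystal $D$, a finite extension $K'$ of $K$, and a $\Q_p$-local system on $\cX_{K'}$ which is associated with $E\oplus D$ and has Hodge--Tate weights in $[0,w]$.
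\end{theorem}

Every $E$ satisfies the hypothesis for some $w$ after a Tate twist. The hypothesis is also necessary for the conclusion, since the Newton polygon of a crystalline representation lies above its Hodge polygon.

The proof is a count of parameters. In this section a \emph{field} is a complete algebraically closed extension $\Omega$ of $C$, and $\tr\,\Omega$ is the transcendence degree of its residue field over that of $C$. Adjoining one element and taking the completed algebraic closure increases $\tr$ by at most $1$. A bundle $\cV$ on $\FF_\Omega$ is a direct sum of stable bundles $\cO(e/h)$ \cite{ff}. We write $\deg^+\cV$ for the total degree of the summands of nonnegative slope.

\begin{lemma}\label{fields}
Let $\Omega'\subseteq\Omega$ be fields.
\begin{enumerate}
\item[(1)] If $Q$ is a $\BdR(\Omega')$-module of length $e$, every element of $Q\otimes\BdR(\Omega)$ is defined over an intermediate field $\Omega''$ with $\tr\,\Omega''\le\tr\,\Omega'+e$.
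\item[(2)] If $\cV$ is a bundle on $\FF_{\Omega'}$, every section of $\cV$ over $\FF_\Omega$ is defined over an intermediate field $\Omega''$ with $\tr\,\Omega''\le\tr\,\Omega'+\deg^+\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose a quotient of $Q$ of length one, and adjoin the image of the element in $\Omega$. Subtract a lift of this image defined over the new field, and use induction on $e$.

For (2) we may assume $\cV=\cO(e/h)$ with $e\ge0$. There is an exact sequence $0\to\cO^h\to\cV\to Q\to0$ with $Q$ of length $e$ supported at $\infty$. Apply (1) to the image of the section in $Q$. Since $H^1(\cO)=0$ and $H^0(\cO)=\Q_p$ over every field, the section itself is defined over $\Omega''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
Let $d$ be the relative dimension of $\cX$ and $r$ the rank of $E$. Let $\mu$ be the sum of the Newton slopes of $E$. It is an integer independent of the point.

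\step1 Put $a=d+r+1$. Let $\Sigma$ be the set of pairs $(l,\alpha)$ with $1\le l\le a$, $\alpha\in\N^d$ and $|\alpha|<w$. Put
$$\lambda=\sum_{(l,\alpha)\in\Sigma}(w-|\alpha|).$$
Then $\lambda\ge aw>\mu$. Choose an integer
\begin{equation}\label{big}
n>d+|\Sigma|\lambda.
\end{equation}
Let $D$ be constant and isoclinic of rank $n$ and slope $(\lambda-\mu)/n$, and put $H=E\oplus D$.

By Serre's theorem, there are a line bundle $\cL$ on $\cX$ and sections $s_1,\dots,s_M$ of $H\otimes\cL$ on $\cX_K$ which generate its jets of order $w-1$. Cover $\cX$ by finitely many affine opens which are \'etale over a torus and trivialize $\cL$. On each of them, the tuples $(\nabla^\alpha s_j)_{|\alpha|<w}$ generate $\bigoplus_{|\alpha|<w}H$.

Fix one of these opens. Let $T$ be its standard pro-\'etale perfectoid cover over $C$, and fix a lift $\ti x$. Put $\Lambda_0=\wh\cE_T\oplus\wh\cD_T$, where $\cD_T$ is the bundle of $D$. For $b=(b_{lj})\in\BdR(C)^{aM}$ put
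$$v_{l\alpha}(b)=\sum_jb_{lj}\,\ti x^*(\nabla^\alpha s_j),\qquad\Lambda(b)=\Lambda_0+\sum_{(l,\alpha)\in\Sigma}\BdR(T)\,\xi^{|\alpha|-w}v_{l\alpha}(b).$$
Call $b$ \emph{good} if the $v_{l\alpha}(b)$ are linearly independent modulo $\xi$ at all points of $T$, and $(\cE_T\oplus\cD_T)[\Lambda(b)]$ is admissible. This depends only on $b$ modulo $\xi^w$.

The good elements form an open subset of $(\BdR(C)/\xi^w)^{aM}$. Indeed, for good $b$ the $v_{l\alpha}(b)$ form a basis of a direct summand of $\Lambda_0$. So there are fixed $w_{lj}\in\End(\Lambda_0)$ such that
$$v_{l\alpha}(b')=\Bigl(1+\sum_{l',j}(b'_{l'j}-b_{l'j})w_{l'j}\Bigr)v_{l\alpha}(b)$$
for all $b'$, and Lemma \ref{perturb} applies. We prove below that the good elements are dense.

Granting this, \eqref{dense} gives $b\in K'^{\,aM}$ which is good for all members of the covering. Put $g_l=\sum_jb_{lj}s_j$. For $1\le i\le w$, let $\Fil^i$ be generated locally by the $\nabla^\alpha g_l$ with $|\alpha|\le w-i$. Put $\Fil^0=H$ and $\Fil^{w+1}=0$. This does not depend on the coordinates or on the trivialization of $\cL$. It is a transversal filtration by subbundles, and its lattice is $\Lambda(b)$. Proposition \ref{descent}(1) gives associated local systems on the members of the covering. They glue by functoriality, and the theorem follows.

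\step2 We begin the proof of density. Fix $b^0$ and $\nu$, and put $\Delta=aMw$. Let $\DD$ be the perfectoid space over $C$ whose tilt is the unit polydisc with the $\Delta$ coordinates $z_{lji}$, $0\le i<w$. Consider the family
$$b_{lj}=b^0_{lj}+p^\nu\sum_{i=0}^{w-1}[z_{lji}]\,\xi^i.$$
Call a point of $T\times_C\DD$ \emph{bad} if one of the following holds there.
\begin{enumerate}
\item[(a)] The $v_{l\alpha}(b)$ are linearly dependent modulo $\xi$.
\item[(b)] The $E$-components of the $v_{l0}(b)$ do not generate $\wh\cE/\xi$.
\item[(c)] Neither (a) nor (b) holds, and $\cF=(\cE\oplus\cD)[\Lambda(b)]$ is not trivial.
\end{enumerate}
By Theorem \ref{kl}(2), the bad set is closed and stable under generization. Its image in the Berkovich space of $\DD$ is compact. We will show that this image misses the Gauss point. Its complement then contains a $C$-point, and this gives a good $b\in b^0+p^\nu\Ainf(C)^{aM}$.

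So take a bad point of rank one, with values in a field $\Omega$. We claim that $b$ modulo $\xi^w$ is defined over a subfield $\Omega_2$ with
\begin{equation}\label{goal}
\tr\,\Omega_2<\Delta.
\end{equation}
If so, induction on $i$ shows that all $z_{lji}$ belong to $\Omega_2^\flat$. Their residues are then algebraically dependent, so the point does not lie over the Gauss point.

\step3 We prove \eqref{goal}. The underlying point of $T$ is defined over a subfield $\Omega_0$ with $\tr\,\Omega_0\le d$. The bundles $\cE,\cD$ and the linear map $b\mapsto(v_{l\alpha}(b))\in\Lambda_0^\Sigma$ are defined over $\Omega_0$. This map is surjective by the choice of the $s_j$. The module $(\BdR/\xi^w)^{aM}$ in which $b$ lives has length $\Delta$.

In case (a), adjoin the $|\Sigma|$ coefficients of a linear relation. Then $b$ lies in a submodule of colength $r+n$ defined over the new field. By Lemma \ref{fields}(1) and \eqref{big}, we can take
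$$\tr\,\Omega_2\le d+|\Sigma|+\Delta-(r+n)<\Delta.$$

In case (b), adjoin the $r$ coefficients of a nonzero linear form on $\wh\cE/\xi$ which kills all $v_{l0}(b)$. Then $b$ lies in a submodule of colength $a$, and we can take
$$\tr\,\Omega_2\le d+r+\Delta-a<\Delta.$$

In case (c), the quotient $\Lambda(b)/\Lambda_0$ has length $\lambda$, so $\deg\cF=0$. Since $\cF$ is not trivial, it has a stable quotient $\cG=\cO(-e/h)$ of rank $h$ with $e\ge1$. Let $\psi:\cE\oplus\cD\to\cG$ be the restriction of the quotient map. By Lemma \ref{model}, the slopes of $\cE$ lie in $[-w,0]$.

We first note that $\psi|_\cD\ne0$. Otherwise $\cF\to\cG$ would factor through the image of $\cF$ in $\cE(w\infty)$. As (b) fails, that image is all of $\cE(w\infty)$. But this bundle has nonnegative slopes, so it has no nonzero map to $\cG$.

Thus the semistable bundle $\cD^\vee\otimes\cG$ has nonnegative slope, and
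$$\deg^+(\cD^\vee\otimes\cG)=h(\lambda-\mu)-en,\qquad\deg^+(\cE^\vee\otimes\cG)\le h\mu.$$
By Lemma \ref{fields}(2), $\psi$ is defined over a field $\Omega_1\supseteq\Omega_0$ with $\tr\,\Omega_1\le d+h\lambda-n$.

Since $\psi(\Lambda(b))=\wh\cG$, the element $b$ lies in the kernel of the map
$$(\BdR/\xi^w)^{aM}\lra\bigoplus_{(l,\alpha)\in\Sigma}\wh\cG/\xi^{w-|\alpha|},\qquad b'\longmapsto\bigl(\psi(v_{l\alpha}(b'))\bigr),$$
which is defined over $\Omega_1$. The target has length $h\lambda$. The module $\wh\cG/\psi(\Lambda_0)$ is a quotient of $\Lambda(b)/\Lambda_0$, so it has length at most $\lambda$. Hence the image has length at least $h\lambda-|\Sigma|\lambda$. By Lemma \ref{fields}(1) and \eqref{big}, we can take
$$\tr\,\Omega_2\le(d+h\lambda-n)+(\Delta-h\lambda+|\Sigma|\lambda)<\Delta.$$
This proves \eqref{goal} in all cases.
\end{proof}

\section{Applications and an example}

In the two corollaries, $\bX$, $\cX$ and $X$ are as in Theorem \ref{main}.

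\begin{corollary}\label{prism}
Every convergent $F$-isocrystal on $X$ is, up to a constant summand, the crystalline realization of an analytic prismatic $F$-crystal on $\cX\otimes_W\cO_{K'}$ for some finite extension $K'$ of $K$.
\end{corollary}

\begin{proof}
By \cite[Theorem A]{gr} (see also \cite{dlms}), the \'etale realization is an equivalence from analytic prismatic $F$-crystals to crystalline $\Z_p$-local systems, and the \'etale and crystalline realizations of an object are associated. Apply this to the local system of Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{ladic}
Suppose that $k$ is finite and $X$ is connected. Let $\ell\ne p$, and let $\cV$ be an irreducible lisse $\ol\Q_\ell$-sheaf on $X$ with determinant of finite order. Fix a $p$-adic place of the field of its Frobenius traces. Then there is a $\Z_p$-local system $\LL$ on a strict neighborhood of some $\cX_{K'}$, crystalline on $\cX_{K'}$, such that the crystalline companion of $\cV$ at this place is a direct summand of $D_{\crys}(\LL)\otimes_{\Q_p}\ol\Q_p$ over the residue field of $K'$.
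\end{corollary}

\begin{proof}
By Abe \cite{abe} for curves and Kedlaya \cite{companions} in general, there is an overconvergent $F$-isocrystal on $X$, with coefficients in a finite extension of $\Q_p$, which has the same Frobenius polynomials as $\cV$ at all closed points. This is the companion. Let $E$ be obtained from it by forgetting the coefficients. The companion is a direct summand of $E\otimes_{\Q_p}\ol\Q_p$, and Theorem \ref{main}(2) applies to $E$.
\end{proof}

Finally, we show that the form of Theorem \ref{proj} cannot be improved in the two respects mentioned in the introduction.

\begin{example}\label{ex}
Let $k$ be algebraically closed and let $X$ be an ordinary elliptic curve. Choose $0\ne c\in H^1_{\crys}(X/W)[1/p]$ with $\varphi c=pc$. It defines an extension of $F$-isocrystals
$$0\lra K\lra E\lra K(-1)\lra0$$
which does not split as a connection. Let $\cX$ be a lift of $X$ whose Serre--Tate parameter is not a root of unity, so that $c\notin\Fil^1H^1_{\mathrm{dR}}(\cX_K)$.

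First, \emph{no $\Q_p$-local system on any $\cX_{K'}$ is associated with $E$ itself.} Otherwise its weights $i\le j$ would satisfy $i+j=1$. By weak admissibility at the classical points, the line bundle $\Fil^j$ would be everywhere complementary to the unit-root subbundle. So $E$ would split as a vector bundle, which means that $c\in\Fil^1H^1_{\mathrm{dR}}$.

Second, \emph{no $\Z_p$-local system on any $\cX_{K'}$ is associated with $E\oplus D$ for a constant $D$.} Suppose that $\LL$ is one, and invert $p$. The comparison theorem \cite[Corollary C]{gr} identifies $D_{\crys}(H^i(\cX_{\ol K},\LL))$ with $H^i_{\crys}(X,E\oplus D)$, functorially in $\LL$. For $i=0$, it shows that the geometric invariants $\LL_0\subset\LL$ form a crystalline representation corresponding to $K\oplus D$. For $i=1$, it shows that the kernel of
$$H^1(\cX_{\ol K},\Q_p)\otimes\LL_0\lra H^1(\cX_{\ol K},\LL)$$
corresponds to the line spanned by $c\otimes(1,0)$. Contracting with $\LL_0^\vee$ gives a subrepresentation of $H^1(\cX_{\ol K},\Q_p)$ corresponding to $Kc$. Its admissibility again forces $c\in\Fil^1H^1_{\mathrm{dR}}$, a contradiction.
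\end{example}

\end{document}
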